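# Harmonic measure on thin boundaries does not detect rectifiability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the conjectured converse of Dahlberg's theorem in higher codimension. For all integers $1\le d\le n-2$ we construct a purely unrectifiable $d$-Ahlfors regular set in $\mathbb R^n$ on which the David–Feneuil–Mayboroda harmonic measure is comparable to $\mathcal H^d$. The same set works for all parameters of the operator. We also settle both directions for the fractional Laplacian of order $1<\alpha<2$ on sets of codimension one: uniform rectifiability implies $A_\infty$, but comparability with surface measure does not imply rectifiability. The last example comes from determining exactly the dimensions in which a Riesz equilibrium measure can be Ahlfors regular.

## 1. Background and results

A measure is *$s$-regular* if it gives mass $\approx r^s$ to every ball of radius $r$ centred on its support, for $r$ up to the diameter of the support. It is then comparable to $\mathcal H^s$ on its support, which is called an $s$-regular set. UR means uniformly rectifiable in the sense of David and Semmes; it includes regularity.

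Classical harmonic measure detects rectifiability. Absolute continuity with respect to $\mathcal H^{n-1}$ on a set of finite measure forces it to be rectifiable there [AHM]. On regular boundaries, the $A_\infty$ property forces uniform rectifiability [HLMN].

Luks [Lu] showed that for $1<\alpha<2$ the fractional Laplacian has a boundary theory of classical type on the complement of a sphere or a hyperplane. He computed the Poisson kernel of the hyperplane by letting a degenerate diffusion hit a plane of codimension two. We ask how harmonic measure on such thin boundaries is related to rectifiability.

### Codimension at least two

Let $\Gamma\subset\mathbb R^n$ be unbounded and $d$-regular, with $d\le n-2$. Put $\sigma=\mathcal H^d|_\Gamma$ and $\delta=\operatorname{dist}(\cdot,\Gamma)$. For $\beta>0$ and $-1<\gamma<1$, David, Feneuil and Mayboroda define the harmonic measure $\omega^X$ as the elliptic measure of
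$$L_{\beta,\gamma}=-\operatorname{div}\big(D_\beta^{\,d+1+\gamma-n}\nabla\big),\qquad D_\beta(X)=\Big(\int|X-y|^{-d-\beta}d\sigma(y)\Big)^{-1/\beta}\approx\delta(X).$$
For flat $\Gamma$ and $\gamma=2-\alpha$, the Poisson kernel is that of [Lu].

They proved $\omega\in A_\infty(\sigma)$ for small Lipschitz graphs [DFM3]. David–Mayboroda [DM] and Feneuil [F] extended this to all UR sets. David, Engelstein and Mayboroda [DEM] found that the converse fails for one "magic" operator, $\beta=n-d-2>0$, $\gamma=0$, for which $D_\beta$ itself is a solution.

The converse was expected to hold otherwise. In [DFM4] it is called "the next big objective", and the magic case is expected "to be the only exception". It was still presented as open in March 2026 [P]. In codimension two there is no magic operator.

We show that the converse fails in every case. For a ball $B$ of radius $r$ centred on $\Gamma$, let $X_B\in B$ denote a point with $\delta(X_B)\approx r$.

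**Theorem A.** *Let $1\le d\le n-2$. For each integer $N\ge100$ there is an explicit unbounded, purely $d$-unrectifiable set $\Gamma\subset\mathbb R^n$, $d$-regular with constants independent of $N$, with the following properties for all $\beta>0$ and $\gamma\in(-1,1)$.*

1. *$\omega^{X_B}(F)\approx\sigma(F)/\sigma(B)$ for all balls $B$ centred on $\Gamma$ and all Borel sets $F\subset B\cap\Gamma$. In particular $\omega\in A_\infty(\sigma)$.*
2. *The Green function with pole at infinity is comparable to $\delta^{1-\gamma}$. Harmonic measure with pole at infinity equals $h\sigma$, where $\log h$ is bounded and Hölder continuous.*
3. *With a suitable normalization, $\|h-1\|_\infty\to0$ as $N\to\infty$, for fixed $\beta,\gamma$.*

Thus even a Hölder continuous, almost constant Poisson kernel does not imply rectifiability.

The idea is simple. A periodic stack of coaxial circles in $\mathbb R^3$ looks like a line from far away. Its isometry group acts transitively on it, so its harmonic measure is uniform for any operator that respects isometries. We repeatedly replace curves by such stacks.

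### The fractional Laplacian

The *$\alpha$-harmonic measure* of a closed set is its hitting distribution for the isotropic $\alpha$-stable process.

**Theorem B.** *Let $n\ge2$ and $1<\alpha<2$. Let $S\subset\mathbb R^n$ be an unbounded UR set of dimension $n-1$, for example any Lipschitz graph. Then the $\alpha$-harmonic measure of $S$ belongs to $A_\infty(\mathcal H^{n-1}|_S)$.*

No connectivity hypothesis is needed. The recent Dahlberg theorem of [CFR] concerns a different measure: the distribution of the jump out of a Lipschitz domain.

For compact $K$, let $\omega_K$ be the equilibrium probability measure for the kernel $|x|^{\alpha-n}$. This is the $\alpha$-harmonic measure with pole at infinity.

**Theorem C.** *Let $0<\alpha\le2$ and $\alpha<n$. If*
$$n-\alpha<s<n-\alpha/2,$$
*there is an $s$-regular Cantor set $K\subset\mathbb R^n$ with $\omega_K\approx\mathcal H^s|_K$. For $1<\alpha<2$ and $s=n-1$, this set is purely unrectifiable. If $\alpha<2$, then for no other $s$ is there a compact $s$-regular set with $\omega_K\approx\mathcal H^s|_K$.*

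For the Laplacian, David, Jeznach and Julia [DJJ] found examples with $s$ close to $n-2$, and left open the construction of Cantor sets for $n\ge3$. Cai, Jeznach and Tolsa [CJT1, CJT2] recently obtained the sharp ranges in the plane and on the line. These are the logarithmic cases $\alpha=n$. Theorem C covers all $\alpha<n$. For $\alpha=1$, $\omega_K$ is the Newtonian equilibrium measure of $K\subset\mathbb R^n\subset\mathbb R^{n+1}$. So Tolsa's threshold $n-\frac12$ for dimension drop on subsets of hyperplanes [T2] is sharp in every dimension.

## 2. Proof of Theorem A

Constants in this section depend only on $n,\beta,\gamma$. The exception is the final bounds in parts 1 and 2, which may also depend on $N$.

### 2.1. The set

Put $N_1=N$ and $N_{k+1}=N_k^2$. In $\mathbb R^3$, let $R_\theta$ be the rotation by $\theta$ about the $x_3$-axis, and let $J(x_1,x_2,x_3)=(x_1,x_3,x_2)$. Define
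$$f_{k,j}(x)=R_{2\pi j/N_k}\big(e_1+N_k^{-1}Jx\big),\qquad j\in\mathbb Z/N_k\mathbb Z.$$
These maps send the horizontal unit circle to $N_k$ small rings threaded on it.

Since $2\sin(\pi/N_k)>6/N_k$, the balls $f_{k,j}(B(0,3))$ are disjoint. They lie in $B(0,1.1)$. Hence there are unique nonempty compact sets $K_k\subset\overline B(0,1.1)$ with $K_k=\bigcup_jf_{k,j}(K_{k+1})$. The set $K_k$ is invariant under $R_{2\pi/N_k}$. Put
$$E=\bigcup_{j\in\mathbb Z}(K_1+2\pi je_3),\qquad \Gamma=E\times\mathbb R^{d-1}\times\{0\}\subset\mathbb R^3\times\mathbb R^{d-1}\times\mathbb R^{n-d-2}.$$

The set $E$ splits into *pieces of generation $k$*. These are congruent copies of $r_kK_k$, where $r_1=1$ and $r_{k+1}=r_k/N_k$. Each has $N_k$ children. Moreover,
$$\operatorname{diam}Q\le2.2\,r_k,\qquad\operatorname{dist}(Q,Q')\ge3.8\,r_k\tag{2.1}$$
for distinct pieces $Q,Q'$ of generation $k$. Let $\mu$ be the measure giving each such piece mass $r_k$.

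*Regularity.* Let $x\in E$ and $r_{k+1}\le t\le r_k$. The ball $B(x,t)$ meets only one piece of generation $k$, and at most $Ct/r_{k+1}$ of its children. The ball $B(x,10t)$ contains at least $t/r_{k+1}$ of them. A similar count applies for $t\ge1$. So $\mu$ is $1$-regular with absolute constants, and $\Gamma$ is $d$-regular. Since pieces of one generation are congruent, $\sigma=c\,\mu\otimes\mathcal L^{d-1}$ for a constant $c\approx1$.

*Pure unrectifiability.* Suppose $\mathcal H^d(\Gamma\cap\Sigma)>0$ for a $d$-dimensional $C^1$ manifold $\Sigma$. At a density point $x$ of $\Gamma\cap\Sigma$ in $\Sigma$, every tangent vector $v=(v',v'',v''')$ satisfies $\delta(x+tv)=o(t)$. This forces $v'''=0$. It also forces $v'=0$, since otherwise $t=3r_k/|v'|$ contradicts (2.1). The tangent space then has dimension at most $d-1$, a contradiction.

### 2.2. Standard elliptic theory

Put $w=\delta^{d+1+\gamma-n}$ and $dm=w\,dX$. Let $B$ be a ball of radius $r$ centred on $\Gamma$, so that $m(B)\approx r^{d+1+\gamma}$. Write
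$$\|u\|_B=\Big(\frac1{m(B)}\int_B|u|^2dm\Big)^{1/2}.$$

Let $A$ be a bounded, symmetric, uniformly elliptic matrix. An *$A$-solution in a ball $U$* is a weak solution of $\operatorname{div}(wA\nabla u)=0$ in $U\setminus\Gamma$ that has locally finite energy in $U$ **and zero trace on $\Gamma\cap U$**. "Positive" means positive off $\Gamma$.

The following facts hold for every $d$-regular set with $d<n-1$. See [DFM1] for $\gamma=0$ and [DFM2], especially Section 15, in general. Here $C_0$ is a large constant.

* **(F1) Caccioppoli and Poincaré inequalities.** A solution in $2B$ satisfies $r\|\nabla u\|_B\lesssim\|u\|_{2B}$. If $f$ lies in $W_0(B\setminus\Gamma)$, the energy closure of $C_c^\infty(B\setminus\Gamma)$, then $\|f\|_B\lesssim r\|\nabla f\|_B$.
* **(F2) Harnack and Carleson estimates.** The complement of $\Gamma$ is a uniform domain. A positive solution in $C_0B$ satisfies $\|u\|_B\approx u(X_B)\approx\sup_{8B}u$.
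* **(F3) Boundary Harnack principle.** If $u,v$ are positive $A$-solutions in $MB$, with $M\ge C_0$, then $\sup_B(v/u)\le(1+CM^{-\kappa})\inf_B(v/u)$, where $\kappa>0$. This is the usual iterated form of the comparison principle.
* **(F4) Boundary measures.** A nonnegative solution $u$ defines a positive measure $\nu_u$ on $\Gamma$ by
$$\int\varphi\,d\nu_u=-\int A\nabla u\cdot\nabla\varphi\,dm .$$
If $u$ is a positive solution in $C_0B$, then $\nu_u(B)\approx r^{d-1+\gamma}u(X_B)$. The Green function with pole $X$ gives $\nu_u=\omega^X$. Also $\omega^{X_B}(B)\approx1$.

By positivity, $u\le v$ implies $\nu_u\le\nu_v$. So the estimate in (F4), usually stated for Green functions, passes to all positive solutions by (F3).

**Lemma 1.** *Let $M\ge C_0^2$. Let $u$ be a positive $A$-solution and $\tilde u$ a positive $\tilde A$-solution in $MB$, where $|A-\tilde A|\le\varepsilon$. Then for some $\lambda>0$,*
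$$\|\tilde u-\lambda u\|_B\le C(M^{-\kappa}+\varepsilon M^C)\|\tilde u\|_B.$$

*Proof.* Let $B'=(M/C_0)B$. Let $v$ be the $A$-solution in $B'$ with $v-\tilde u\in W_0(B'\setminus\Gamma)$. It is nonnegative by the maximum principle. Testing both equations with $v-\tilde u$ gives $\|\nabla(v-\tilde u)\|_{B'}\lesssim\varepsilon\|\nabla\tilde u\|_{B'}$. By (F1), $\|v-\tilde u\|_{B'}\lesssim\varepsilon\|\tilde u\|_{2B'}$. Iterating (F2), we get
$$\|v-\tilde u\|_B\lesssim\varepsilon M^C\|\tilde u\|_B.$$
We may assume that $\varepsilon M^C$ is small, since otherwise the claim is trivial. Then $v\not\equiv0$, so $v>0$ by Harnack's inequality. Now (F3) gives $\lambda>0$ with $|v-\lambda u|\lesssim M^{-\kappa}v$ on $B$. ∎

From now on $A=(D_\beta/\delta)^{d+1+\gamma-n}I$. Let $G$ be the Green function with pole at infinity. It is a positive $A$-solution in all of $\mathbb R^n$, obtained as a normalized limit of Green functions. By (F3) it is unique up to a constant factor. Harmonic measure with pole at infinity is $\omega=\nu_G$.

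If an isometry $\tau$ preserves $\Gamma$, uniqueness gives $G\circ\tau=c_\tau G$. If $\tau$ has finite order, then $c_\tau=1$. The same holds for a translation, because Harnack chains bound $G(\tau^jX)$ above and below by powers of $j$. Therefore
$$\omega=\nu\otimes\mathcal L^{d-1},$$
where $\nu$ is a measure on $E$, invariant under translation by $2\pi e_3$ and under $R_{2\pi/N}$. We can thus normalize $G$ so that
$$\nu(Q)=\mu(Q)\quad\text{for all pieces of generations 1 and 2.}\tag{2.2}$$

### 2.3. Approximate symmetries

Fix a piece $Q$ of generation $k\ge2$ and put $P=N_{k-1}$. Assume $P\ge P_0$, where $P_0=P_0(n,\beta,\gamma)$ is large.

Apply a similarity of $\mathbb R^n$ so that $Q=K_k$. This changes the operator and the measures only by constant factors, and we keep the same notation. Let $R$ be a rotation about the $x_3$-axis by any multiple of $2\pi/N_k$. Maps of $\mathbb R^3$ are extended to $\mathbb R^n$ by the identity in the other variables.

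**Lemma 2.** *There is a diffeomorphism $\Phi$ of $\mathbb R^3$, equal to $R$ on $B(0,2)$, such that $\tilde G=G\circ\Phi$ is a positive $\tilde A$-solution in $B(0,P^{1/8})\subset\mathbb R^n$, with*
$$|\tilde A-A|\lesssim P^{-a},\qquad a=\min(1/2,\beta/8).$$
*The boundary measure of $\tilde G$ is $\tilde\omega(F)=\omega(\Phi(F))$.*

*Proof.* The children of the parent of $Q$ are the sets $T_j(Q)$, $-P/2<j\le P/2$, where $T_j=f_{k-1,0}^{-1}f_{k-1,j}$. With $\theta=2\pi j/P$,
$$T_jx=c_j+JR_\theta Jx,\qquad c_j=P(\cos\theta-1,\,0,\,\sin\theta).$$
Hence
$$c_j=2\pi je_3+O(j^2/P),\qquad JR_\theta J=I+O(|j|/P),\qquad|c_j|\ge4|j|.$$

Put $\ell=P^{1/4}$. The isometry $S_j=T_jRT_j^{-1}$ maps $T_j(Q)$ onto itself. Because $R$ fixes $e_3$, for $|j|\le\ell$ we have
$$\|S_j-R\|_{C^1(B(c_j,3))}\lesssim P^{-1/2}.$$
Fix $\chi\in C_c^\infty(B(0,3))$ with $\chi=1$ on $B(0,2)$, and set
$$\Phi(x)=Rx+\sum_{|j|\le\ell}\chi(x-c_j)\,(S_jx-Rx).$$
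The balls $B(c_j,3)$ are disjoint, so $|D\Phi-R|\lesssim P^{-1/2}$ everywhere. Thus $\Phi$ is a diffeomorphism with bi-Lipschitz constant $1+O(P^{-1/2})$. It equals $S_j$ on $B(c_j,2)$, and $S_0=R$.

Consequently $\Phi$ preserves both the set
$$\Gamma'=\bigcup_{|j|\le\ell}T_j(Q)\times\mathbb R^{d-1}\times\{0\}$$
and the measure $\sigma|_{\Gamma'}$. The rest of $\Gamma$ lies at distance at least $3\ell$ from the origin. In particular $\Phi^{-1}(\Gamma)$ and $\Gamma$ agree in $B(0,\ell)$.

Let $|X|<\ell^{1/2}=P^{1/8}$ and $X\notin\Gamma$. Substituting $\Phi(y)$ for $y$ gives
$$\int_{\Gamma'}\frac{d\sigma(y)}{|\Phi(X)-y|^{d+\beta}}=\big(1+O(P^{-1/2})\big)\int_{\Gamma'}\frac{d\sigma(y)}{|X-y|^{d+\beta}}.$$
The corresponding integrals over $\Gamma\setminus\Gamma'$ are $O(\ell^{-\beta})$, whereas $D_\beta(X)^{-\beta}\gtrsim\ell^{-\beta/2}$. Therefore
$$D_\beta(\Phi(X))=(1+O(P^{-a}))\,D_\beta(X).$$
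Changing variables in the weak formulation proves the lemma, with
$$w\tilde A=(D_\beta\circ\Phi)^{d+1+\gamma-n}\,|\det D\Phi|\,(D\Phi)^{-1}(D\Phi)^{-T}.\qquad∎$$

### 2.4. Children receive almost equal mass

**Lemma 3.** *There is $c>0$ such that $\nu(Q'')/\nu(Q')=1+O(P^{-c})$ for any two children $Q',Q''$ of $Q$.*

*Proof.* Fix $R$ and take $\tilde G$ from Lemma 2. We identify $Q$ with $Q\times\{0\}\subset\Gamma$.

*Step 1: comparison on each ball.* Apply Lemma 1 with $M=P^b$, where $b\in(0,1/8)$ is small enough that $M^C\le P^{a/2}$. For every ball $B$ centred on $Q$ of radius at most $4$, we obtain $\lambda_B>0$ with
$$\|\tilde G-\lambda_BG\|_B\le\eta\|\tilde G\|_B,\qquad\eta\lesssim P^{-2c},$$
for some $c>0$. In particular $\|\tilde G\|_B\approx\lambda_B\|G\|_B$.

*Step 2: one constant for all balls.* Suppose $B_1\subset B_2$ are two such balls whose radii differ by a factor at most $4$. By (F2) and the triangle inequality,
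$$|\lambda_{B_1}-\lambda_{B_2}|\,\|G\|_{B_1}\lesssim\eta\|\tilde G\|_{B_1}.$$
So $\lambda_{B_2}/\lambda_{B_1}=1+O(\eta)$.

Fix $x_0\in Q$ and put $\lambda=\lambda_{B(x_0,4)}$. The children of $Q$ have scale $\rho=1/N_k=P^{-2}$. For any $x\in Q$, a chain of $O(\log P)$ such inclusions joins $B(x,12\rho)$ to $B(x,1)\subset B(x_0,4)$. Since $\eta\log P\lesssim P^{-c}$, the function $f=\tilde G-\lambda G$ satisfies
$$\|f\|_{B(x,12\rho)}\lesssim P^{-c}\lambda\|G\|_{B(x,12\rho)}\qquad(x\in Q).\tag{2.3}$$
We may assume $c\le a$.

*Step 3: comparison of fluxes.* Let $Q'$ be a child of $Q$, let $x\in Q'$, and put $B=B(x,6\rho)$. The function $f$ has zero trace, and off $\Gamma$ it solves
$$\operatorname{div}(w\tilde A\nabla f)=-\lambda\operatorname{div}\big(w(\tilde A-A)\nabla G\big).$$
Test this equation with $f\zeta^2$, where $\zeta$ is a cutoff between $B$ and $2B$. With (2.3), (F1) and (F2), this gives
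$$\rho\|\nabla f\|_B\lesssim\|f\|_{2B}+P^{-a}\lambda\rho\|\nabla G\|_{2B}\lesssim P^{-c}\lambda G(X_B).$$

Let $z$ be the centre of $Q'$, that is, $z=f_{k,j}(0)$ for the appropriate $j$. Fix a smooth $\psi$, supported in the unit ball of $\mathbb R^{n-3}$, with integral $1$ over $\mathbb R^{d-1}\times\{0\}$. When $d=1$ this means $\psi(0)=1$. Put
$$\varphi(X',Y)=\chi\big((X'-z)/\rho\big)\,\psi(Y/\rho),\qquad(X',Y)\in\mathbb R^3\times\mathbb R^{n-3}.$$
Then $\varphi$ is supported in $B$, and
$$\int\varphi\,d\omega=\rho^{d-1}\nu(Q'),\qquad\int\varphi\,d\tilde\omega=\rho^{d-1}\nu(RQ').$$
By (F4),
$$\begin{aligned}\rho^{d-1}|\nu(RQ')-\lambda\nu(Q')|&\le\int\big|\tilde A\nabla f+\lambda(\tilde A-A)\nabla G\big|\,|\nabla\varphi|\,dm\\&\lesssim P^{-c}\lambda\rho^{d-1+\gamma}G(X_B)\\&\lesssim P^{-c}\lambda\,\omega(B(x,\rho))\lesssim P^{-c}\lambda\rho^{d-1}\nu(Q').\end{aligned}$$
The last inequality uses (2.1).

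*Step 4: conclusion.* We have shown that $\nu(RQ')=\lambda(1+O(P^{-c}))\nu(Q')$ for every child $Q'$, with the same $\lambda$. Since $R$ permutes the children, summing over $Q'$ gives $\lambda=1+O(P^{-c})$. Finally, $R$ can be chosen to send any given child to any other. ∎

### 2.5. End of the proof

Return to the original coordinates. Let $h_k$ be the function equal to $\nu(Q)/\mu(Q)$ on each piece $Q$ of generation $k$. By (F4) and periodicity, $h_k$ takes finitely many values, all positive. Lemma 3 gives
$$\|\log h_{k+1}-\log h_k\|_\infty\lesssim N_{k-1}^{-c}\qquad\text{whenever }N_{k-1}\ge P_0.$$
Thus $\log h_k$ converges uniformly to a bounded function $\log h$, and $\nu=h\mu$.

Suppose $x,y$ lie in different children of one piece of generation $k$, with $N_{k-1}\ge P_0$. Then $|x-y|\ge r_{k+1}\ge N_{k-1}^{-4}$, so
$$|\log h(x)-\log h(y)|\lesssim N_{k-1}^{-c}\le|x-y|^{c/4}.$$
This proves Hölder continuity. Up to a constant factor $\omega=h\sigma$, and (F4) gives $G\approx\delta^{1-\gamma}$. This is part 2.

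If $N\ge P_0$, we may start from $h_2=1$, which holds by (2.2). Then $h=1+O(N^{-c})$, which is part 3.

For part 1, choose $X\notin2C_0B$ with $\delta(X)\approx\operatorname{dist}(X,B)\approx r$. By (F3), the Green function with pole $X$ is comparable on $B$ to a multiple of $G$. Hence $\omega^X$ is comparable on $B$ to a multiple of $\omega$, and so to a multiple of $\sigma$. Harnack's inequality transfers this to $\omega^{X_B}$. The estimate $\omega^{X_B}(B)\approx1$ identifies the multiple. ∎

## 3. Proof of Theorem B

We adapt Feneuil's integration by parts [F] to the Caffarelli–Silvestre extension [CS]. Put $d=n-1$ and $\sigma=\mathcal H^d|_S$. Regard $S$ as a subset of $\mathbb R^n\times\{0\}\subset\mathbb R^{n+1}$. For $X=(x,t)$ put $\delta(X)=\operatorname{dist}(X,S)$ and $dm=|t|^{1-\alpha}dX$.

### 3.1. Reduction to a Carleson estimate

The domain $\mathbb R^{n+1}\setminus S$ is uniform, since $S$ has codimension two. The weight belongs to $A_2$. For balls of radius $r$ centred on $S$ we have $m(B)/(r\sigma(B))\approx r^{2-\alpha}$, with $2-\alpha<1$. So the axioms of [DFM2] hold, and $\operatorname{div}(|t|^{1-\alpha}\nabla)$ has an elliptic measure $\omega^X$ on $S$.

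We check that $\omega^{(x,0)}$ is the $\alpha$-harmonic measure. The Riesz potential of $\sigma|_{B(y,R)}$, $y\in S$, is $\lesssim R^{\alpha-1}$ everywhere and $\gtrsim R^{\alpha-1}$ on $B(y,R)$. So the probability of hitting $S$ is bounded below uniformly in the starting point. By the zero–one law it equals one.

For $f\in C_c(S)$, the solution $u(X)=\int f\,d\omega^X$ is bounded, continuous, even in $t$, and equal to $f$ on $S$. By [CS], its trace $u(\cdot,0)$ is $\alpha$-harmonic off $S$. Optional stopping and quasi-left-continuity show that $u(x,0)$ is the expected value of $f$ at the hitting point, as claimed.

We use the criterion "weak BMO solvability implies $A_\infty$" of Feneuil and Poggi [FP], which holds in the setting of [DFM2]. Since $m(B(X,\delta/4))\approx\delta^{n+2-\alpha}$, it states that $\omega\in A_\infty(\sigma)$ provided
$$\int_B|\nabla u|^2\delta^{\alpha-1}dm\lesssim R^d\tag{3.1}$$
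for all solutions $0\le u\le1$ in $\mathbb R^{n+1}\setminus S$ and all balls $B$ of radius $R$ centred on $S$.

### 3.2. A divergence-free field that is almost a gradient

Define
$$H(X)=\int\frac{X-y}{|X-y|^{n+2-\alpha}}\,d\sigma(y),\qquad J_i(X)=\int\frac{d\sigma(y)}{|X-y|^{d+i}},\qquad F=c_0J_1^{1+\alpha}J_2^{-\alpha}.$$
Differentiating the kernel shows that $\operatorname{div}(|t|^{1-\alpha}H)=0$ weakly off $S$. By regularity, $F\approx\delta^{\alpha-1}$ and $|H|+|\nabla F|\lesssim\delta^{\alpha-2}$.

Suppose $\sigma$ is replaced by a flat measure $\vartheta\mathcal H^d|_\Pi$, and let $\rho=\operatorname{dist}(\cdot,\Pi)$. Then $H=c\vartheta\rho^{\alpha-2}\nabla\rho$ and $J_i=c_i\vartheta\rho^{-i}$. We can therefore fix $c_0>0$ so that $\nabla F=H$ for every flat measure.

For the actual measure $\sigma$, put $V=\nabla F-H$. We claim that
$$\int_{2B}|V|^2\delta^{1-\alpha}dm\lesssim R^d.\tag{3.2}$$

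Let $\operatorname{dist}_{y,r}(\sigma,\mu)=r^{-d-1}\sup|\int f\,d(\sigma-\mu)|$, where the supremum is over $1$-Lipschitz functions supported in $B(y,r)$. Let $a(y,r)\lesssim1$ be the infimum of this quantity over flat $\mu$. Tolsa [T1] proved that $a(y,r)^2d\sigma(y)\,dr/r$ is a Carleson measure when $S$ is UR. By Cauchy–Schwarz, the same holds with $a$ replaced by
$$b(y,r)=\sum_{j\ge0}2^{-j(2-\alpha)}a(y,2^jr).$$

Let $y\in S$, $|X-y|\le2\delta(X)$ and $8\delta(X)\le r\le16\delta(X)$. We show that
$$|V(X)|\lesssim r^{\alpha-2}b(y,r).\tag{3.3}$$
We may assume that $b(y,r)$ is small. Choose nearly optimal flat measures $\mu_j$ for the balls $B(y,2^jr)$. Then $\mu_0$ has density $\approx1$, and its plane lies at distance $\approx r$ from $X$. Moreover,
$$\operatorname{dist}_{y,2^jr}(\sigma,\mu_0)\lesssim\sum_{i\le j}a(y,2^ir).$$
This is trivial unless the sum is small. In that case the densities, directions and rescaled positions of consecutive $\mu_i$ differ by at most a constant times the corresponding terms (see [T1]), and we add these differences.

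Let $\mathcal K$ be a kernel that is smooth off the origin and homogeneous of degree $-d-p$, with $p\ge2-\alpha$. A dyadic partition of unity now gives
$$\Big|\int\mathcal K(X-z)\,d(\sigma-\mu_0)(z)\Big|\lesssim r^{-p}\,b(y,r).$$
Apply this to $H,J_1,J_2,\nabla J_1,\nabla J_2$. The field $V$ is a smooth function of these quantities and vanishes for $\mu_0$, so (3.3) follows.

For fixed $X$, the admissible pairs $(y,r)$ have $d\sigma\,dr/r$-measure $\approx\delta(X)^d$. For fixed $(y,r)$, the admissible points $X$ have $m$-measure $\lesssim r^{n+2-\alpha}$. So Fubini's theorem and the Carleson bound for $b$ turn (3.3) into (3.2).

### 3.3. Proof of (3.1)

Take a standard Lipschitz cutoff $\varphi$, supported in $2B\cap\{\delta\ge\varepsilon\}$ and equal to $1$ on $B\cap\{\delta\ge2\varepsilon\}$. Since $m(2B\cap\{\delta\approx r\})\lesssim R^dr^{3-\alpha}$, we have, uniformly in $\varepsilon$,
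$$\int\big(|\nabla\varphi|\delta^{\alpha-2}+|\nabla\varphi|^2\delta^{\alpha-1}\big)dm\lesssim R^d.$$
Let $I=\int|\nabla u|^2F\varphi^2dm<\infty$. Test the equation for $u$ with $uF\varphi^2$, and the equation for $H$ with $u^2\varphi^2$. This gives
$$I=\int u^2\varphi\,H\cdot\nabla\varphi\,dm-\int u\varphi^2\,\nabla u\cdot V\,dm-2\int uF\varphi\,\nabla u\cdot\nabla\varphi\,dm.$$
By (3.2) and Cauchy–Schwarz, $I\lesssim R^d+I^{1/2}R^{d/2}$. Hence $I\lesssim R^d$. Letting $\varepsilon\to0$ proves (3.1). ∎

## 4. Proof of Theorem C

### 4.1. Preliminaries

Put $q=n-\alpha$ and $U^\mu=|\cdot|^{-q}*\mu$. Let $I_K$ be the energy of $\omega_K$, and put $g_K=I_K-U^{\omega_K}\ge0$. Then $g_K/I_K$ is the probability of never hitting $K$. If $K$ is a finite union of closed balls, $g_K$ is continuous and vanishes on $K$.

We use the following classical facts [La].

* **Domination principle.** If $\mu$ has finite energy, $c\ge0$, and $U^\mu\le U^\nu+c$ holds $\mu$-a.e., then it holds everywhere.
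* **Mean values.** Potentials are $\alpha$-superharmonic, and $\alpha$-harmonic off the support of the measure.
* **Balls.** For $\alpha<2$, the exit distribution of the unit ball from $|z|<1$, and its hitting distribution from $|z|>1$, have density
$$c\,\Big|\frac{1-|z|^2}{1-|y|^2}\Big|^{\alpha/2}|z-y|^{-n}.\tag{4.1}$$
For all $\alpha\le2$, the exit distributions from points $|z|\le1/2$ are mutually comparable and have a finite moment of order $\alpha/2$. Also $g_{\overline B(0,1)}(z)\approx\min(1,(|z|-1)^{\alpha/2})$ for $|z|>1$.

**Lemma 4.** *Let $K$ be a finite union of closed balls with $K\cap B(x,3r)=\overline B(x,r)$. If $g_K\le\lambda\big(1+(|\cdot-x|/r)^{\alpha/2}\big)$, then*
$$g_K\le C_1\lambda\big(\operatorname{dist}(\cdot,\overline B(x,r))/r\big)^{\alpha/2},\qquad C_1=C_1(n,\alpha).$$

*Proof.* Take $x=0$ and $r=1$. Only points with $1<|z|<2$ need attention. Let $Y$ be the exit position from this annulus. For $\alpha<2$, the Ikeda–Watanabe formula shows that the law of $Y$ on $\{|y|\ge4\}$ is comparable to a multiple of $|y|^{-n-\alpha}dy$. For $\alpha=2$ it has no mass there. Hence
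$$g_K(z)=\mathbb E^zg_K(Y)\lesssim\lambda\,\mathbb P^z(|Y|\ge2)\lesssim\lambda\,g_{\overline B(0,1)}(z).\qquad∎$$

### 4.2. Iterated Fekete points

Let $\theta=s-q\in(0,\alpha/2)$. For a large integer $N$ put
$$\rho=N^{-1/s},\qquad r_k=\rho^k,\qquad\lambda_k=r_k^\theta.$$
Start with $Z_0=\{0\}$. Given $Z_k$, let $K_k=\bigcup_{x\in Z_k}\overline B(x,r_k)$. Let $Z_{k+1}$ be a set of $N^{k+1}$ points of $K_k$ minimizing $\sum_{x\ne y}|x-y|^{-q}$.

Write $\omega_k,I_k,g_k$ for the objects attached to $K_k$. Define the probability measures
$$\mu_k=r_k^s\sum_{x\in Z_k}\omega_{\overline B(x,r_k)}.$$
Below, $o(\cdot)$ refers to $N\to\infty$ and is uniform in $k$. With $C_2=C_1(I_0+1)$, we prove by induction that
$$g_k\le C_2\lambda_k\big(\operatorname{dist}(\cdot,K_k)/r_k\big)^{\alpha/2}.\tag{4.2}$$
For $k=0$ this follows from Lemma 4.

Assume (4.2), and write $r=r_{k+1}$, $\lambda=\lambda_{k+1}$, $Z=Z_{k+1}$. Then
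$$g_k\le\eta\lambda\big(\operatorname{dist}(\cdot,K_k)/r\big)^{\alpha/2},\qquad\eta=C_2\rho^{\alpha/2-\theta}=o(1).\tag{4.3}$$
This is where $s<n-\alpha/2$ is used.

For $x\in Z$ put $V_x=r^s\sum_{y\in Z\setminus\{x\}}|\cdot-y|^{-q}$ and $v_x=V_x(x)$. By minimality, $V_x\ge v_x$ on $K_k$. Integrating against $\omega_k$ gives $v_x\le I_k$. By domination,
$$V_x\ge(v_x/I_k)\,U^{\omega_k}\ge v_x-g_k\quad\text{on }\mathbb R^n.\tag{4.4}$$

The next step is a variant of Dahlberg's separation argument for Fekete points [D]. Let $y\in Z\setminus\{x\}$. Average (4.4) against the exit distribution of $B(y,Lr)$ from $y$. The term of $V_x$ coming from $y$ contributes at most $\lambda L^{-q}$, and the other terms are superharmonic. With (4.3), this gives
$$v_y-r^s|x-y|^{-q}+\lambda L^{-q}\ge v_x-C\eta\lambda L^{\alpha/2}.$$
Choose $L=\eta^{-1/\alpha}$, and use the same inequality with $x$ and $y$ exchanged. We get
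$$|v_x-v_y|+\lambda\,(r/|x-y|)^q=o(\lambda).$$
So for large $N$ the points of $Z$ are $10r$-separated, and $v_x=v+o(\lambda)$ for a common number $v$.

The function $V_x-v_x$ has mean zero for the exit distribution of $B(x,4r)$ from $x$. By (4.3) and (4.4), its negative part has mean $o(\lambda)$. Hence so does its absolute value. By comparability of exit distributions,
$$V_x=v+o(\lambda)\quad\text{on }\overline B(x,2r).$$

Now
$$U^{\mu_{k+1}}=r^sU^{\omega_{\overline B(x,r)}}+V_x*\omega_{\overline B(0,r)}.\tag{4.5}$$
Therefore $U^{\mu_{k+1}}=v+I_0\lambda+o(\lambda)$ on $K_{k+1}$. Integrating against $\omega_{k+1}$ gives $I_{k+1}=v+I_0\lambda+o(\lambda)$. Domination in both directions gives
$$\|U^{\mu_{k+1}}-U^{\omega_{k+1}}\|_\infty=o(\lambda).\tag{4.6}$$

Dropping the first term of (4.5), and using (4.3), (4.4) and (4.6), we obtain
$$g_{k+1}\le(I_0+o(1))\lambda+\eta\lambda\big(\operatorname{dist}(\cdot,K_k)/r\big)^{\alpha/2}.\tag{4.7}$$
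Since $Z\subset K_k$, Lemma 4 applies at every $x\in Z$, with $(I_0+1)\lambda$ in place of $\lambda$. This proves (4.2) for $k+1$.

### 4.3. The limit set

By (4.3) and (4.7), both $g_k$ and $g_{k+1}$ are $O(\lambda_{k+1})$ on $K_k\cup K_{k+1}$. Computing the mutual energy of $\omega_k$ and $\omega_{k+1}$ in two ways gives $I_k-I_{k+1}=O(\lambda_{k+1})$. By domination,
$$\|U^{\omega_k}-U^{\omega_{k+1}}\|_\infty\lesssim\lambda_{k+1}.$$

The sets $\bigcup_{x\in Z_k}\overline B(x,2r_k)$ decrease to a compact set $K$. Any weak limit $\omega$ of the $\omega_k$ is a probability measure on $K$, and its potential is the uniform limit of the $U^{\omega_k}$. By (4.2) this potential is constant on $K$. So $\omega=\omega_K$.

Since $\sum_{j>k}\lambda_j=o(\lambda_k)$, (4.6) gives $\|U^\omega-U^{\mu_k}\|_\infty=o(\lambda_k)$. For $x\in Z_k$, take a standard bump function $\varphi$ equal to $1$ on $\overline B(x,2r_k)$ and supported in $B(x,3r_k)$. Then $\|(-\Delta)^{\alpha/2}\varphi\|_1\lesssim r_k^q$, and
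$$\omega(\overline B(x,2r_k))-r_k^s=c\int(U^\omega-U^{\mu_k})\,(-\Delta)^{\alpha/2}\varphi\,dy=o(r_k^s).$$

Fix $N$ large. For every $z\in K$ and every $k$, we conclude that $\omega(\overline B(z,4r_k))\approx r_k^s$, and that $K$ misses the annulus $\{4r_k<|y-z|<6r_k\}$. Thus $\omega$ is $s$-regular with support $K$, and $K$ is a Cantor set. For $s=n-1$, the empty annuli give pure unrectifiability as in Section 2.1.

### 4.4. Sharpness

We follow the touching-point idea used by Tolsa [T2] for $\alpha=1$. Let $\alpha<2$, and let $K$ be compact and $s$-regular with $\omega_K\approx\mathcal H^s|_K$.

Finite energy forces $\theta=s-q>0$. By regularity of $\omega_K$, the function $g=g_K$ is Hölder continuous with every exponent that is at most $\theta$ and less than $1$. It vanishes on $K$.

After a similarity, $K\subset\overline B(0,1)$ and some $x_0\in K$ has $|x_0|=1$. Put $z_t=(1+t)x_0$. Comparison with the ball gives $g(z_t)\gtrsim t^{\alpha/2}$ for small $t$. Since $\alpha/2<1$, it follows that $\theta\le\alpha/2$.

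Suppose that $\theta=\alpha/2$. Let $r=\operatorname{dist}(z,K)$ be small, and let $\varphi$ be a bump function of scale $r$ at a point of $K$ nearest to $z$. Then
$$r^s\lesssim\int\varphi\,d\omega_K=-c\int g\,(-\Delta)^{\alpha/2}\varphi\,dy\lesssim r^n\int\frac{g(y)\,dy}{(r+|y-z|)^{n+\alpha}}\lesssim r^qg(z).$$
The last step uses Harnack's inequality inside $B(z,r/2)$ and (4.1) outside it. So $g\gtrsim\operatorname{dist}(\cdot,K)^{\alpha/2}$ near $K$.

Since $s<n$, for small $R$ a fixed proportion of $B(0,1)\cap\{R<|y-x_0|<2R\}$ lies at distance $\gtrsim R$ from $K$. By the strong Markov property, $g(z_t)$ is at least the integral of $g$ against the hitting distribution (4.1) of the unit ball. Each small dyadic $R>t$ contributes $\gtrsim t^{\alpha/2}$ to this integral. Hence $g(z_t)\gtrsim t^{\alpha/2}\log(1/t)$, which contradicts Hölder continuity of order $\alpha/2$. Therefore $\theta<\alpha/2$. ∎
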